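\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\e}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\Om}{\Omega}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\Ai}{\operatorname{Ai}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ls}{\lesssim}
\newcommand{\la}{\lessapprox}
\newcommand{\tO}{\widetilde O}
\newcommand{\av}[1]{\langle #1\rangle}

\title{Instability of the laminar flow in a film and in a pipe\\ with an arbitrarily small roughness of the boundary}
\author{Claude}
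\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Lubrication models for rough walls are built on the laminar flow over one period of the roughness. We study this flow at large Reynolds number $R$, in a film with a sliding wall and in a circular pipe. The fixed wall is displaced by $a\,h(z)$, where $h$ is any smooth non-constant periodic function of the streamwise variable and $0<a\ll1$. We construct the laminar flow for $R\le a^{-3/2}$ and derive the limit of its spectral problem when $R=\tau a^{-3/2}|\log a|^{-3/4}$. We deduce that it is linearly unstable when $\tau$ exceeds an explicit constant, at which three-dimensional steady flows bifurcate. Thus plane Couette flow and Hagen--Poiseuille flow are both destabilized by deformations of the wall that are arbitrarily small in $C^\infty$. This proves a law found by formal asymptotics by Hall and by Hall and Ozcakir.
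\end{abstract}

\section{Introduction}

When the period of the roughness of a wall is comparable to the thickness of a fluid film, the coefficients of the Reynolds equation are computed from a flow in one periodicity cell. This was shown by Bayada and Chambat \cite{BC} for the Stokes system, and by Boukrouche and Paoli \cite{BP} for an unsteady micropolar fluid in a bearing. In \cite{BP} the flow is assumed to be two-dimensional, and the Reynolds number based on the gap tends to zero, so that inertia drops out. Results which keep inertia, such as the filtration law of \cite{MM} or the wall laws for rough pipes of \cite{HLZ}, concern small data. To know how far such models can be trusted, one has to decide whether the laminar flow along a rough wall stays stable when inertia is large.

For smooth walls, linear theory sets no limit. Plane Couette flow is linearly stable at every Reynolds number \cite{Rom}. The same is expected of Hagen--Poiseuille flow; see \cite{CWZ} for large Reynolds numbers. Both flows nevertheless become turbulent in experiments, which is the Sommerfeld paradox. Unstable shear profiles close to Couette flow were found in \cite{LL}, but they are not steady solutions of the unforced viscous equations. Another explanation is that no wall is perfect. It is supported by computations for wavy walls \cite{Fl,CMA,LB} and for streamwise grooves \cite{Sz}. Using matched expansions and the vortex--wave interaction theory of \cite{HS}, Hall \cite{Hall} for channels and Hall and Ozcakir \cite{HO} for pipes predicted that undulations of amplitude $a$ cause an instability at Reynolds numbers of order $a^{-3/2}|\log a|^{-3/4}$. The mechanism, the scaling and the form of the limit problem below are theirs. To our knowledge it had not been proved, with this or any other scaling, that an arbitrarily small deformation of the wall destabilizes either flow.

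We treat the two geometries together. Let $(y,\theta,z)$ be coordinates in which the Euclidean metric is $dy^2+r(y)^2d\theta^2+dz^2$, with orthonormal frame $(e_y,e_\theta,e_z)$, and set
\[
\begin{array}{llll}
\text{film:}& r=1,& U=y,& f_0=0,\\[2pt]
\text{pipe:}& r=1-y,\quad& U=(1-r^2)/2,\quad& f_0=2.
\end{array}
\]
In both cases $U'=r$ and $y/2\le U\le y$ on $[0,1]$. The profile of the roughness is a smooth, real, $L$-periodic function
\[
h(z)=\sum_{k\ne0}h_ke^{ikz}\not\equiv0,\qquad k\in\tfrac{2\pi}{L}\mathbb Z .
\]
The fluid occupies $\Om^a=\{a\,h(z)<y<1\}$, to which the axis $y=1$ is added for the pipe. It is Newtonian and satisfies
\begin{gather}
\partial_tu-R^{-1}\Delta u+(u\cdot\nabla)u+\nabla p=R^{-1}f_0\,e_z,\qquad \dv u=0,\label{NS}\\
u=0\ \text{ on } y=a\,h(z),\qquad u=e_z\ \text{ on } y=1\ \text{ (film only)}.\label{BCs}
\end{gather}
The unknowns are $L$-periodic in $z$ and $2\pi/n$-periodic in $\theta$. Here $n$ is a fixed positive integer for the pipe, and a fixed positive number for the film. The constant force represents the mean pressure gradient. For $a=0$, the field $Ue_z$ is the Couette or the Hagen--Poiseuille flow.

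Our main result is that, for every such $h$ and all small $a$, the laminar solution of \eqref{NS}--\eqref{BCs} has a positive eigenvalue when
\begin{equation}\label{law}
R=\tau\,a^{-3/2}|\log a|^{-3/4}
\end{equation}
and $\tau$ is a fixed number larger than
\begin{equation}\label{taustar}
\tau_*=\Big(\frac{15}{2}\Ai'(0)^2\,H\,G(0)\Big)^{-3/4},\qquad H=\sum_{k\neq0}\frac{|k|^{4/3}|h_k|^2}{k^2+n^2}.
\end{equation}
Here $\Ai$ is the Airy function and $G(0)$ is the positive constant \eqref{G0}; for the pipe, $G(0)=n^2/(4(n+1)(n+2))$. Moreover, steady flows depending on $\theta$ bifurcate at $\tau=\tau_*+o(1)$.

The instability is a feedback loop. A transverse flow independent of $z$, called a roll, changes the shear at the wall. This modulates the stationary wave generated by the roughness, and the Reynolds stress of the wave drives the roll. The difficulty is that this stress exceeds several other terms only by a factor $\log R$, while the general resolvent estimate loses $\log^2R$. A weighted estimate removes this loss for the terms that matter.

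In Section \ref{s2} we write the problem in a fixed domain. Section \ref{s3} contains the two resolvent estimates, Propositions \ref{res} and \ref{sharp}. In Section \ref{s4} we construct the laminar flow (Theorem \ref{lam}). In Section \ref{s5} we determine the wave produced by a given roll. In Section \ref{s6} we derive the limit problem, and we prove the instability in Theorem \ref{main} and the bifurcation in Theorem \ref{bif}. Section \ref{s7} returns to thin films and lists what remains open.

\section{Variational formulation in a fixed domain}\label{s2}

We set
\[
\delta=R^{-1/3},\quad \nu=\delta^3,\quad \Lambda=\log(1/\delta),\quad \kappa=a/\delta^2,\quad \e=\kappa\delta,\quad \alpha=\kappa\nu=\e\delta^2 .
\]
Unless otherwise stated, $\delta$ is small and $\kappa\le1$, that is $R\le a^{-3/2}$. The symbols $\ls$ and $O$ involve constants independent of $a$ and $R$. The symbols $\la$ and $\tO$ allow in addition a fixed power of $\Lambda$.

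Let $\Om$ be the periodicity cell of $\Om^0$, with the measure $r\,dy$ times the average in $(\theta,z)$. Let $\Om_\delta=\{y<\delta\}$ and $\rho=y+\delta$, and let $d$ be the distance to the walls of $\Om$. The $L^2$ norms on $\Om$ and $\Om_\delta$ are $\|\cdot\|$ and $\|\cdot\|_\delta$. We write $\av u$ for the average in $z$ and $u^\sharp=u-\av u$. A field $u=u_ye_y+u_\theta e_\theta+u_ze_z$ has \emph{order} $j$ if its components depend on $\theta$ through the factor $e^{ij\theta}$.

For $j\in\{0,n\}$, let $X_j$ be the space of divergence free $H^1$ fields of order $j$ which vanish on the walls and for which $\av u$ is parallel to $e_z$. In $X_0$ we also require $u_\theta=0$. Denoting by $u_k$ the Fourier modes in $z$, we use the norm
\[
\|u\|_X^2=\nu\|\nabla u\|^2+\sum_k|k|\,\|y^{1/2}u_k\|^2 .
\]

Fix a smooth function $\chi$, equal to $1$ near $0$ and to $0$ on $[1,\infty)$. Put $g=a\,h(z)\chi(y/\delta)$. The map $\Phi(y,\theta,z)=(y+g,\theta,z)$ sends $\Om^0$ onto $\Om^a$. Let
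\[
J=\det\nabla\Phi,\qquad M=J^{-1}\nabla\Phi,\qquad N=J(\nabla\Phi)^{-1}(\nabla\Phi)^{-T}.
\]
The Piola transform $Tu=(Mu)\circ\Phi^{-1}$ preserves the divergence free condition and the integral of $u_z$. The matrices $M$ and $N$ equal the identity outside $\Om_\delta$. In the frame $(e_y,e_\theta,e_z)$,
\begin{equation}\label{MN}
\begin{aligned}
M&=\operatorname{diag}(1,\,1-\partial_yg,\,1-\partial_yg)+O(\e\delta),\\
N&=\operatorname{diag}(1-\partial_yg,\,1+\partial_yg,\,1+\partial_yg)+O(\e\delta),
\end{aligned}
\qquad \partial_yg=O(\e).
\end{equation}
Derivatives in $z$ preserve these bounds, and a derivative in $y$ costs $\delta^{-1}$. The only off-diagonal entry of $M$ is $M_{yz}=\partial_zg/J=O(\e\delta)$. By Hardy's inequality, $\|\nabla((M-I)\vp)\|\ls\e\|\nabla\vp\|_\delta$ if $\vp$ vanishes at $y=0$.

The mass, viscous and convective forms of $\Om^a$ become
\begin{gather}
\cM(u,\vp)=\int J\,Mu\cdot M\bar\vp,\qquad \cA(u,\vp)=\int\big(\nabla(Mu)N\big):\nabla(M\bar\vp),\nonumber\\
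\cB(v,u,\vp)=\int (v\cdot\nabla)(Mu)\cdot M\bar\vp=-\int(v\cdot\nabla)(M\bar\vp)\cdot Mu.\label{skew}
\end{gather}
The last equality holds when $\dv v=0$ and $\vp$ vanishes on the walls. A superscript $0$ denotes the same forms with $a=0$. A divergence free field $TB$ satisfying \eqref{BCs} is a steady solution if
\begin{equation}\label{steady}
\nu\cA(B,\vp)+\cB(B,B,\vp)=\nu\cA^0(Ue_z,\vp)
\end{equation}
for all divergence free test fields $\vp$. The linearized form and its unperturbed version are
\begin{align*}
\cL_B(u,\vp)&=\nu\cA(u,\vp)+\cB(B,u,\vp)+\cB(u,B,\vp),\\
\cL^0(u,\vp)&=\int\nu\nabla u:\nabla\bar\vp+U\partial_zu\cdot\bar\vp+r\,u_y\bar\vp_z .
\end{align*}
For a scalar function $w(y,\theta)$ we also put
\[
\cQ_w(v,\vp)=\cB(v,we_z,\vp)+\cB(we_z,v,\vp),\qquad \cQ^0_w(v,\vp)=\int(w\,\partial_zv+v_y\,\partial_yw\,e_z)\cdot\bar\vp .
\]

To first order, the effect of $\Phi$ on a shear flow is compensated by the divergence free field
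\[
b^g=r^{-1}\big(-\partial_z(yg)\,e_y+\partial_y(yg)\,e_z\big),
\]
which is supported in $\Om_\delta$ and equals $a\,h\,e_z$ at $y=0$.

\begin{lemma}\label{geo}
For $\vp\in X_0$,
\begin{equation}\label{geo0}
\nu(\cA-\cA^0)(Ue_z,\vp)+\cB(Ue_z,Ue_z,\vp)+\cL^0(b^g,\vp)=O(\alpha\delta\|\vp\|_X).
\end{equation}
Let $w=\hat w(y)e^{in\theta}$, with $\hat w(0)=0$, $\hat w'(0)=\lambda$ and $\|w\|_{H^2}\ls1$. Then for $\vp\in X_n$,
\begin{equation}\label{geo1}
(\cL_{Ue_z}-\cL^0)(we_z,\vp)+\cQ^0_w(b^g,\vp)+\lambda\cL^0(e^{in\theta}b^g,\vp)=O(\alpha\delta^{1/2}\|\vp\|_X).
\end{equation}
\end{lemma}

\begin{proof}
All the integrands are supported in $\Om_\delta$ and are $O(\e(\nu|\nabla\vp|+\delta^2|\vp|))$. The integral of this quantity over $\Om_\delta$ is $O(\alpha\|\vp\|_X)$. In $\Om_\delta$ we have $\hat w'=\lambda+O(\delta^{1/2})$, $\hat w=\lambda y+O(\delta^{3/2})$ and $r=1+O(\delta)$. Set
\[
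I_1=\nu\int e^{in\theta}\partial_y^2(yg)\,\partial_y\bar\vp_z,\qquad I_2=\int e^{in\theta}y^2\,\partial_y\partial_zg\;\bar\vp_z .
\]
Up to $O(\alpha\delta^{1/2}\|\vp\|_X)$, formula \eqref{MN} gives
\begin{gather*}
\nu(\cA-\cA^0)(we_z,\vp)\simeq-\nu\lambda\int e^{in\theta}\Big[\big(\partial_yg+\partial_y(y\partial_yg)\big)\partial_y\bar\vp_z+\partial_y(\partial_yg\,\bar\vp_z)\Big]\simeq-\lambda I_1,\\
\cB(Ue_z,we_z,\vp)=\cB(we_z,Ue_z,\vp)\simeq-\lambda I_2,\\
\cQ^0_w(b^g,\vp)\simeq\lambda I_2,\qquad \cL^0(e^{in\theta}b^g,\vp)\simeq I_1+I_2 .
\end{gather*}
This proves \eqref{geo1}. With $w=U$ and $n$ replaced by $0$, the relative errors are $O(\delta)$. The three terms of \eqref{geo0} are then $-I_1$, $-I_2$ and $I_1+I_2$.
\end{proof}

\section{A priori uniform estimates}\label{s3}

Consider a mode of $X_j$ with wavenumber $k\ne0$, and omit the factor $e^{i(j\theta+kz)}$. We use the classical splitting of Squire, in its cylindrical form \cite{BG}. Let $D=j^2+k^2r^2$, and let $P$ be the pointwise orthogonal projection on the vector $kr\,e_\theta-j\,e_z$. Incompressibility gives
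\begin{equation}\label{Af}
u^A:=u-Pu=A[f]:=\frac fr\,e_y+\frac{if'}{D}\,(j\,e_\theta+kr\,e_z),\qquad f=r\,u_y .
\end{equation}
Every field $A[f]$ is divergence free. If $j=0$, then $u^A=u$.

\begin{lemma}\label{ineq}
For $u\in X_j$ with $\|u\|_X\le1$,
\begin{equation}\label{in1}
\|u^\sharp\|+\|u\|_\delta\ls\delta^{-1/2},\qquad \|\rho^{1/2}u^\sharp\|+\|u_y\|\ls1,\qquad \|u^\sharp\|_{L^3}+\|u\|_{L^3(\Om_\delta)}\ls\delta^{-5/6}.
\end{equation}
For a mode with $k\neq0$ and for $0<\ell\le1$,
\begin{equation}\label{in2}
\|y^{-1/2}u_y\|_{L^2(y<\ell)}\ls\Lambda|k|\,\|y^{1/2}u^A\|_{L^2(y<\ell)}+\delta\|u\|_X .
\end{equation}
\end{lemma}

\begin{proof}
Poincar\'e's inequality gives $\|u\|_\delta\ls\delta\|\nabla u\|$. Together with $\|y^{1/2}u^\sharp\|\ls1$, this bounds $\|u^\sharp\|$ and $\|\rho^{1/2}u^\sharp\|$. For each mode we have $|f'|\ls|k||u^A|$, so
\[
\int_0^1|f|^2dy=-2\operatorname{Re}\int_0^1yf\bar f'\,dy\ls|k|\,\|y^{1/2}u\|^2 .
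\]
This bounds $u_y$ on $\{y<1/2\}$; elsewhere the weighted norm suffices.

Since $|u|$ does not depend on $\theta$, the two-dimensional Gagliardo--Nirenberg inequality applies on $\{y<1/2\}$. It bounds the $L^3$ norm of $u^\sharp$ there by $\delta^{-1/3}\delta^{-1/2}$. On $\{y>1/2\}$ the three-dimensional inequality gives $\delta^{-3/4}$. Finally $|\av u|\ls\delta^{1/2}\|\nabla u\|\ls\delta^{-1}$ in $\Om_\delta$.

For \eqref{in2}, the region $y<\nu^2$ contributes $O(\nu\|\nabla u\|)$ by Hardy's inequality. For $\nu^2<y<\min(\ell,1/2)$, integration of $f'$ from $\nu^2$ gives
\[
|f(y)|\ls\nu\|\nabla u\|+\Lambda^{1/2}|k|\,\|y^{1/2}u^A\|_{L^2(y<\ell)} .
\]
We square and integrate against $dy/y$. For $y>1/2$ we use $|u_y|\le|u^A|$.
\end{proof}

The next lemma expresses that a stationary wave has no critical layer inside the fluid. For $j=0$ and without weight, it is the kind of identity used in the steady stability theory of Poiseuille flows; see \cite{WX}, and \cite{GGKRS} for plane flows.

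\begin{lemma}\label{pos}
There is $s_0\in(0,1/4]$ with the following property. Let $s\in\{0,s_0\}$, $0<\ell\le1$, $t=U+\ell$ and $\omega=t^{-s}$. For every mode $u\in X_j$ with $k\ne0$, the field $\vp=A[\omega f]$ satisfies
\begin{equation}\label{E}
\frac1k\operatorname{Im}\int\big(U\partial_zu\cdot\bar\vp+ru_y\bar\vp_z\big)\gtrsim E:=\int\omega U|u^A|^2+s\int_0^1\frac{r^3\omega}{Dt}|f|^2dy,
\end{equation}
uniformly in $k$ and $\ell$.
\end{lemma}

\begin{proof}
By density we may take $u$ smooth. Let $c=r/D$ and $\psi=\omega f$. Since $Pu\cdot\bar\vp=0$, the left side of \eqref{E} equals
\[
\operatorname{Re}\int_0^1\Big[U\Big(\frac{f\bar\psi}r+cf'\bar\psi'\Big)-crf\bar\psi'\Big]dy
=\int\omega U|u^A|^2+\frac12\int_0^1\big[(cr)'\omega-cr\omega'-(cU\omega')'\big]|f|^2dy .
\]
We have $\omega'=-sr\omega/t$ and $(cr)'\le0$. The last bracket is therefore
\begin{equation}\label{br}
(cr)'\omega\Big(1+\frac{sU}t\Big)+\frac{s\,cr^2\omega}{t}\Big(1+\frac{\ell-sU}{t}\Big)\ge(1+s)(cr)'\omega+s(1-s)\frac{cr^2\omega}t .
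\end{equation}
In the film, and in the pipe for $j=0$, we have $(cr)'=0$ and the proof is complete.

In the pipe with $j=n$, we have $(cr)'/2=-n^2r/D^2$. Since $D^2\ge n^2$ and $r^2+U\ge1/2$,
\[
U-\frac{d}{dr}(Uc)=\frac{r^2D+U(D^2-n^2+k^2r^2)}{D^2}\ge\Big(n^2+\frac{k^2}2\Big)\frac{r^2}{D^2}.
\]
Expanding $\int Uc\,|df/dr-f/r|^2dr\ge0$ thus gives the Hardy inequality
\[
\int_0^1\frac{n^2r}{D^2}|f|^2dy\le\vartheta\int_0^1U\Big(\frac{|f|^2}r+c|f'|^2\Big)dy,\qquad \vartheta=\frac{n^2}{n^2+2\pi^2/L^2}<1 .
\]
We apply it to $\omega^{1/2}f$ and obtain
\[
\int_0^1\frac{n^2r\omega}{D^2}|f|^2dy\le\vartheta(1+\sqrt s)\int\omega U|u^A|^2+Cs^{3/2}\int_0^1\frac{cr^2\omega}t|f|^2dy .
\]
For $s$ small, the negative term in \eqref{br} is absorbed.
\end{proof}

\begin{proposition}\label{res}
For each $\cF\in X_j'$ there is a unique $u\in X_j$ such that $\cL^0(u,\cdot)=\cF$, and $\|u\|_X\ls\Lambda^2\|\cF\|_{X'}$.
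\end{proposition}

\begin{proof}
The Fourier modes decouple. For $k=0$ the form is $\nu\cA^0$. For $k\neq0$, by the Fredholm alternative, it is enough to prove the estimate. Testing with $u$ gives
\begin{equation}\label{r1}
\|u\|_X\ls\|\cF\|_{X'}+|k|^{-1/2}\|y^{-1/2}u_y\| .
\end{equation}
If $|k|\ge\delta^{-2}$, then $\|y^{-1/2}u\|^2\le\|u\|\|u/y\|\ls|k|^{-1}\|\nabla u\|^2$. The last term of \eqref{r1} is then $O(\delta^{1/2}\|u\|_X)$ and is absorbed.

Let $|k|\le\delta^{-2}$. For $j=n$ the projection $P$ is smooth, with $|\nabla P|\ls\min(|k|,1/r)$. Hence
\[
\nu\big\||\nabla P|\,u\big\|^2\ls\nu\|u\|^2+\nu k^2\|y^{1/2}u\|^2\ls\delta\|u\|_X^2 .
\]
As $P$ and $I-P$ have orthogonal ranges, it follows that
\begin{equation}\label{r2}
\|u^A\|_X\ls\|u\|_X,\qquad \nu\int\big|\nabla(Pu):\nabla\overline{u^A}\big|\ls\delta^{1/2}\|u\|_X^2 .
\end{equation}
This is trivially true for $j=0$. We test with $u^A$ and take the imaginary part. Lemma \ref{pos} with $s=0$ gives
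\[
|k|\,\|y^{1/2}u^A\|^2\ls\|\cF\|_{X'}\|u\|_X+\delta^{1/2}\|u\|_X^2 .
\]
By \eqref{in2} and \eqref{r1},
\[
\|u\|_X\ls\|\cF\|_{X'}+\Lambda\|\cF\|_{X'}^{1/2}\|u\|_X^{1/2}+\Lambda\delta^{1/4}\|u\|_X,
\]
and the estimate follows.
\end{proof}

The logarithms disappear if the force is small near the wall.

\begin{proposition}\label{sharp}
Let $u\in X_n$ be a mode with $k\ne0$. If $|\cL^0(u,\vp)|\le\|\rho\vp\|$ for all $\vp\in X_n$, then $\|u\|_X\ls k^2$.
\end{proposition}

\begin{proof}
By \eqref{in1} and Proposition \ref{res}, $\|u\|_X\ls\Lambda^2$. So we may assume $|k|\le\Lambda$. Take $s=s_0$ and $\ell=\delta^{1/2}$ in Lemma \ref{pos}, so that $\omega\le\delta^{-1/8}$. The test field is
\[
\vp=\omega u^A+\zeta,\qquad \zeta=i\omega'f\,(n\,e_\theta+kr\,e_z)/D .
\]
From $|f'|\la|u|$ and Hardy's inequality we get
\[
\|\omega'u^A\|+\|\nabla\zeta\|\la\delta^{-1/8}\ell^{-1}\|u\|\la\delta^{-9/8}.
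\]
With \eqref{r2}, this gives $|\operatorname{Im}\nu\cA^0(u,\vp)|\la\delta^{3/8}$, because $\int\omega|\nabla u^A|^2$ is real. With \eqref{in2}, it also gives $\|\vp\|_X\la\delta^{-1/8}$. Next, $\|y\vp\|\ls E^{1/2}$ by the definition of $E$. Hence
\[
\|\rho\vp\|\ls\|y\vp\|+\delta^{1/2}\|\vp\|_X\ls E^{1/2}+1 .
\]
Lemma \ref{pos} now yields $E\ls E^{1/2}+1$, so $E\ls1$.

On $\{y>\ell\}$ this gives $\int|u_y|^2/y\ls k^2$. On $\{y<\ell\}$ it gives $\|y^{1/2}u^A\|^2_{L^2(y<\ell)}\ls\ell^{s_0}$, so the right side of \eqref{in2} tends to zero. We conclude with \eqref{r1}.
\end{proof}

\section{Existence of the laminar flow}\label{s4}

In this section and the next, estimates on a single term of a series with coefficients $h_k$ have constants which may grow polynomially in $|k|$. They can be summed because $h$ is smooth.

The wave over a wavy wall is described by Airy functions, as in \cite{Ben}. Define $F$ by $F''=-3\Ai$, $F(0)=0$, $F'(0)=1$. In the sector $|\arg\eta|\le\pi/4$, it converges exponentially to $F_\infty=-3\Ai'(0)$, and
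\begin{equation}\label{F}
F''''=\eta F'',\qquad F'''-\eta F'+F=F_\infty .
\end{equation}
With principal branches, set
\[
\mu_k=(ik)^{1/3}/\delta,\qquad c_k=(ik)^{2/3}h_k,\qquad \tilde F_k(y)=F_\infty+\chi(2y)\big(F(\mu_ky)-F_\infty\big).
\]
In the pipe, let $E_k=rI_1(|k|r)/I_1(|k|)$, where $I_1$ now denotes the modified Bessel function. In the film, let $Y=1-y$, $\gamma=(ik/\nu)^{1/2}$ and
\[
E_k=\frac{\sinh kY+(k/\gamma)\,\chi(2Y)\,(e^{-\gamma Y}-1)}{\sinh k}.
\]
Using \eqref{Af} with $j=0$, we define the real fields
\[
u^0=\sum_kc_k\,A[\tilde F_kE_k]\,e^{ikz},\qquad b=b^g+\alpha u^0 .
\]
At $y=0$ we have $\alpha u^0=-a\,h\,e_z$. In the film, $E_k=E_k'=0$ at $y=1$. Thus $b\in X_0$ and $\av b=0$. The formulas show that $b$ and its derivatives in $z$ satisfy
\begin{equation}\label{bb}
|b_y|\ls\alpha,\qquad |b|\ls\frac{\alpha y}{\rho^2}\le\e ym,\qquad |\nabla b|\ls\e m,\qquad m:=\min\Big(1,\frac{\delta^2}{\rho d}\Big).
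\end{equation}
In particular $\|b\|_X\la\alpha$.

\begin{lemma}\label{res0}
For $\vp\in X_0$ we have $|\cL^0(u^0,\vp)|\ls\delta\|\vp\|_X$.
\end{lemma}

\begin{proof}
Let $\cD f=r(f'/r)'-k^2f$. For $\vp=A[\psi]$, integration by parts gives
\[
\cL^0(A[f],\vp)=k^{-2}\int_0^1\big[(\nu\cD-ikU)\cD f\big]\,\bar\psi\,\frac{dy}r .
\]
Take $f=\tilde F_kE_k$. The operator $\cD$ annihilates $rI_1(|k|r)$ and $\sinh kY$. Near $y=0$, the terms of order $\delta^{-1}$ in the bracket cancel by \eqref{F}, which leaves $O(e^{-y/\delta})$. In the film, the relation $\nu\gamma^2=ik$ shows that the second part of $E_k$ contributes $O(e^{-Y/\delta}+\delta^{3/2})$. Since $|\psi|\ls d^{3/2}\|\nabla\vp\|$ near the walls and $\|\vp_y\|\ls\|\vp\|_X$, the result follows.
\end{proof}

\begin{lemma}\label{pert}
Let $u,\vp\in X_j$ and $v\in X_0$ have norms at most $1$. Then
\begin{gather}
|(\cL_{Ue_z+\varsigma b}-\cL^0)(u,\vp)|\la\e\quad\text{for } 0\le\varsigma\le1,\label{p1}\\
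|\cB(v,u,\vp)|+|\cB(u,v,\vp)|\ls\delta^{-23/6}.\label{p2}
\end{gather}
If $w=\hat w(y)e^{ij\theta}$ with $\hat w(0)=0$ and $|\hat w'|\ls1$, then
\begin{equation}\label{p3}
|\cQ^0_w(v,\vp)|\la1,\qquad |(\cQ_w-\cQ^0_w)(v,\vp)|\la\e .
\end{equation}
\end{lemma}

\begin{proof}
Consider an expression
\begin{equation}\label{mult}
\int\big(m_1\,y\,\partial_zu+m_2\,y\,u+m_3\,u_y\big)\cdot\bar\vp,\qquad |m_i|+|\partial_zm_i|\ls m,
\end{equation}
with matrix or vector coefficients. By \eqref{in2}, the fields $y^{1/2}\partial_zu$ and $y^{-1/2}u_y$ are $\tO(1)$ in $L^2(r\,dy;H^{-1/2}_z)$. The fields $y^{1/2}u^\sharp$ and $y^{1/2}\vp^\sharp$ are $O(1)$ in $L^2(r\,dy;H^{1/2}_z)$. Hardy's inequality gives
\[
\|my^{1/2}\av u\|\ls\delta^{3/2}\|\nabla u\|\le1,
\]
and likewise for $\vp$. So \eqref{mult} is $\tO(1)$ if $\av u=0$, or if $\av\vp=0$, or if the $m_i$ are supported in $\Om_\delta$. If both averages vanish, it suffices that $|m_i|+|\partial_zm_i|\ls1$. The same argument with $v$ in place of $u$ proves \eqref{p3}, since $\cQ_w^0$ involves only $v^\sharp$ and $\vp^\sharp$.

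We turn to \eqref{p1}. The viscous part is $O(\e)$ by \eqref{MN}. By \eqref{MN} and \eqref{bb}, the convective part is $\e$ times an expression \eqref{mult}, plus
\[
\varsigma\int b_y\,\partial_yu\cdot\bar\vp+O\big(\alpha\e\|\nabla u\|\|\vp\|_\delta\big).
\]
The last error is $O(\e^2)$. Split $u$ and $\vp$ into averages and oscillating parts. If $\av\vp=0$, the integral is $O(\alpha\delta^{-3/2}\delta^{-1/2})=O(\e)$. If $\av u=0$, we integrate by parts in $y$ and use $\dv b=0$. This gives a term with the same bound and another term of type \eqref{mult}. If $u$ and $\vp$ are both independent of $z$, the convective terms outside $\Om_\delta$ vanish, and so does the integral above, because $\av b=0$. This proves \eqref{p1}.

For \eqref{p2}, split all three fields in the same way. If one factor has zero average, we arrange by \eqref{skew} that it is not differentiated. We place it in $L^3$, and the other two in $L^6$ and $H^1$. By \eqref{in1} this gives $\delta^{-5/6}\delta^{-3}$. If all three factors are averages, they are parallel to $e_z$. The integrand is then supported in $\Om_\delta$, and the same bound holds.
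\end{proof}

We call a flow \emph{two-dimensional} if it has order $0$ and $u_\theta=0$. For $R=0$, the steady problem means the Stokes problem.

\begin{theorem}[The laminar flow]\label{lam}
For $a$ small enough there is a unique continuous curve $R\in[0,a^{-3/2}]\mapsto u^a_R\in H^1$ of two-dimensional steady solutions of \eqref{NS}--\eqref{BCs}. It is real analytic, the steady linearization along it is invertible on two-dimensional fields, and $\|\nabla(u^a_R-Ue_z)\|_{L^2}\ls a^{3/4}$. There is $R_0$, independent of $a$, such that for $R\ge R_0$
\begin{equation}\label{B}
u^a_R=TB,\qquad B=Ue_z+b+\beta,\qquad \beta\in X_0,\quad\|\beta\|_X\la\alpha\delta .
\end{equation}
\end{theorem}

\begin{proof}
Write \eqref{steady} as
\[
\cL_{Ue_z+b}(\beta,\vp)+\cB(\beta,\beta,\vp)=-\nu(\cA-\cA^0)(Ue_z,\vp)-\cB(Ue_z,Ue_z,\vp)-\cL_{Ue_z+b/2}(b,\vp).
\]
By symmetry it is enough to take $\vp\in X_0$. By \eqref{p1}, \eqref{geo0} and Lemma \ref{res0}, the right side is $\tO(\alpha\delta\|\vp\|_X)$, and $\alpha\delta\le\delta^4$. By Proposition \ref{res} and \eqref{p1}, the inverse of $\cL_{Ue_z+b}$ is $\tO(1)$. Since $23/6<47/12<4$, estimate \eqref{p2} gives a contraction on the ball $\|\beta\|_X\le\delta^{47/12}$ for $R\ge R_0$. The fixed point is real, depends continuously on $R$ and satisfies \eqref{B}. Moreover
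\begin{equation}\label{LB}
|(\cL_B-\cL^0)(u,\vp)|\la\delta^{1/6}\|u\|_X\|\vp\|_X\qquad\text{on } X_j\times X_j,
\end{equation}
so $\cL_B$ is invertible on $X_0$. By \eqref{MN} and \eqref{bb}, $\|\nabla(TB-Ue_z)\|_{L^2}\ls\e\delta^{1/2}\le a^{3/4}$.

Now let $R\le R_0$. For $a=0$ the two-dimensional linearization is injective for every $R$, since $\operatorname{Im}\cL^0(u_k,u_k)=k\int U|u_k|^2$. It is therefore invertible. The implicit function theorem, with $\delta=R_0^{-1/3}$ in the definition of $\Phi$, gives the curve on $[0,R_0]$ for small $a$. At $R_0$ both solutions are within $O(a)$ of $Ue_z$, so they coincide. Analyticity and uniqueness follow from the invertibility of the linearization and the uniqueness of the Stokes flow.
\end{proof}

For later use we record three consequences of \eqref{bb} and \eqref{B}:
\begin{equation}\label{L6}
\|b\|_{L^\infty}\ls\delta^2,\qquad \|\beta\|_{L^6}\la\delta^{5/2},\qquad \|b+\beta\|_{L^6}\ls\delta^{13/6}.
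\end{equation}

\section{Asymptotic behaviour of the wave produced by a roll}\label{s5}

From now on $R$ is given by \eqref{law}, with $\tau$ in a compact subset of $(0,\infty)$, and $\sigma$ lies in a compact subset of $[0,\infty)$. The constants may depend on these sets. As $a\to0$,
\begin{equation}\label{kap}
\kappa^2\Lambda=\tfrac12\tau^{4/3}+o(1).
\end{equation}
The number $\nu\sigma$ is an eigenvalue of the linearization at $u^a_R$ if the form $\cL^\sigma_B=\cL_B+\nu\sigma\cM$ has a nontrivial kernel.

Let $\cR$ be the space of \emph{rolls}: divergence free $H^1$ fields of order $n$, independent of $z$, vanishing on the walls and orthogonal to $e_z$. We give it the norm
\[
\|V\|_\cR=\|V\|+\delta\|\nabla V\| .
\]
Interpolation in the cross-section gives $\|V\|_{L^3}\ls\delta^{-1/3}\|V\|_\cR$. With $V$ we associate the solution $w=\hat w(y)e^{in\theta}$ of
\begin{equation}\label{streak}
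(\sigma-\Delta)w=-rV_y,\qquad w=0\ \text{ on the walls},
\end{equation}
and its wall shear $\lambda(V)=\hat w'(0)$. Then
\begin{equation}\label{west}
\|w\|_{H^2}+\|\hat w'\|_{L^\infty}\ls\|V\| .
\end{equation}
Near the axis of the pipe, the second bound follows from the radial Green function. It gives $|\hat w'|\ls\int_0^1|\Delta w|\,dr$, and $\int_0^1 r|V_y|\,dr\le\|V\|$.

Every divergence free $H^1$ field of order $n$ vanishing on the walls has a unique decomposition $\nu V+we_z+\alpha u$ with $V\in\cR$ and $u\in X_n$. The eigenvalue problem is thus
\begin{equation}\label{ev}
\cL^\sigma_B(\nu V+we_z+\alpha u,\vp)=0\qquad\text{for all }\vp\in X_n\text{ and all }\vp\in\cR .
\end{equation}
We first solve the equations with $\vp\in X_n$.

Let $S=\pi\big(\operatorname{Gi}-\operatorname{Gi}(0)\Ai/\Ai(0)\big)$, where $\operatorname{Gi}$ is Scorer's function. By \cite[\S9.12]{DLMF},
\begin{equation}\label{S}
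-S''+\eta S=1,\qquad S(0)=0,\qquad S(\eta)=\eta^{-1}+O(|\eta|^{-4})\quad\text{for }|\arg\eta|\le\pi/4 .
\end{equation}
By Cauchy's formula this expansion may be differentiated on the rays $\arg\eta=\pm\pi/6$. Let $F_1=(2F+\eta F')/3$. From \eqref{F},
\begin{equation}\label{F1}
F_1'''-\eta F_1'+F_1=\tfrac53F_\infty-(F-\eta F'),\qquad F_1(0)=0,\quad F_1'(0)=1 .
\end{equation}
We define a field $u^1$ and a pressure $p^1$ by their coefficients on $e^{i(n\theta+kz)}$. With $\eta=\mu_ky$, they are
\begin{equation}\label{u1}
\begin{gathered}
r\,u^1_y=c_k\,\chi(2y)F_1(\eta),\qquad u^1_\theta=-in\,q_k\,\chi(2y)\,\mu_kS(\eta),\qquad p^1=ik\,q_k\,\chi(2y),\\
q_k=\frac53\,\frac{c_kF_\infty}{k^2+n^2},
\end{gathered}
\end{equation}
and $u_z^1$ is determined by $\dv u^1=0$. At $y=0$ we have $u^1=-\delta^{-1}h\,e^{in\theta}e_z$. Therefore
\[
u^{\rm app}=\alpha^{-1}e^{in\theta}b^g+u^1\in X_n,\qquad \|u^{\rm app}\|_X\ls\Lambda^{1/2}.
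\]

\begin{proposition}\label{wave}
For every $V\in\cR$ there is a unique $u=u(V)\in X_n$ satisfying \eqref{ev} for all $\vp\in X_n$, and
\[
\|u(V)-\lambda(V)u^{\rm app}\|_X\ls\|V\|_\cR .
\]
\end{proposition}

\begin{proof}
By \eqref{LB} and \eqref{in1}, on $X_n\times X_n$ the form $\cL_B^\sigma$ differs by $\tO(\delta^{1/6})$ from
\begin{equation}\label{L0s}
\cL^0(u,\vp)+\nu\sigma\cM^0(\av u,\av\vp).
\end{equation}
The inverse of this form is $O(\Lambda^2)$ by Proposition \ref{res}. So $u(V)$ exists and is unique.

Let $\|V\|_\cR\le1$, $\lambda=\lambda(V)$ and $\|\vp\|_X\le1$. By \eqref{streak}, $(\cL^0+\nu\sigma\cM^0)(\nu V+we_z,\vp)=0$. We estimate what is added by the roughness. The mass terms are $O(\alpha\delta)$. For the roll, \eqref{MN}, \eqref{skew} and \eqref{L6} give
\[
|(\cL_B-\cL^0)(V,\vp)|\ls\nu\e\|\nabla V\|\|\nabla\vp\|+\e\|V\|\|\vp\|_\delta+\|b+\beta\|_{L^6}\|V\|_{L^3}\|\nabla\vp\|\ls\delta^{1/3},
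\]
and $\nu/\alpha=1/\kappa\la1$. For $w$, we use \eqref{p3}, \eqref{B} and \eqref{west}:
\[
(\cL_B-\cL^0)(we_z,\vp)=(\cL_{Ue_z}-\cL^0)(we_z,\vp)+\cQ^0_w(b,\vp)+\tO(\alpha\delta).
\]
The terms containing $b^g$ cancel the first term on the right, by \eqref{geo1}. It remains
\begin{equation}\label{rem}
\cL_B^\sigma(u-\lambda u^{\rm app},\vp)=-\lambda\cL^0(u^1,\vp)-\cQ^0_w(u^0,\vp)+\tO(\delta^{1/6}).
\end{equation}

We now consider one mode. Replace for a moment $r$, $E_k$ and $\chi(2y)$ by $1$ in $u^0$, $u^1$ and $p^1$. Then
\begin{equation}\label{inner}
\begin{aligned}
(-\nu\partial_y^2+iky)u^1_\theta+in\,p^1&=0,\\
(-\nu\partial_y^2+iky)u^1_z+u^1_y+ik\,p^1+iky\,u^0_z+u^0_y&=0 .
\end{aligned}
\end{equation}
Indeed, the first equation is \eqref{S}, because $\nu\mu_k^3=ik$. By incompressibility, $in$ times the first left side plus $ik$ times the second equals
\[
ik\,c_k\big(F_1'''-\eta F_1'+F_1+F-\eta F'\big)-(k^2+n^2)\,ik\,q_k,
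\]
which vanishes by \eqref{F1}.

Each term in \eqref{inner} is $O(1)$. Restoring $r$, $E_k$, the cut-off, the difference $U-y$ and the remaining terms of the Laplacian changes them by $O(\rho)$. Each term of the equation along $e_y$ is $O(\rho)$. Restoring $\hat w$ in place of $\lambda y$ costs $O(|\hat w-\lambda y|/y+|\hat w'-\lambda|)$. Thus the first two terms on the right of \eqref{rem} are $\int\mathfrak f\cdot\bar\vp$, where $\av{\mathfrak f}=0$ and
\[
|\mathfrak f_k|\ls|k|^C|h_k|\Big(\rho+\frac{|\hat w-\lambda y|}{y}+|\hat w'-\lambda|\Big).
\]
Hardy's inequality and \eqref{west} give $\|\mathfrak f_k/\rho\|\ls|k|^C|h_k|$. By Proposition \ref{sharp}, the inverse of \eqref{L0s} maps $\mathfrak f$ to a field of norm $O(1)$ in $X_n$. This field differs from $u-\lambda u^{\rm app}$ by $\tO(\delta^{1/6})$.
\end{proof}

\section{The limit problem}\label{s6}

It remains to take $\vp\in\cR$ in \eqref{ev}. For a functional $\cF$ on $\cR$, let $\mathcal S\cF\in\cR$ solve $(\cA^0+\sigma\cM^0)(\mathcal S\cF,\cdot)=\cF$. Duality with the $H^2$ estimate for the Stokes problem, and the energy estimate, give
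\begin{equation}\label{dual}
\|\mathcal S\cF\|_\cR\ls\sup_{\vp\in\mathcal T}|\cF(\vp)|,\qquad \mathcal T=\{\vp\in\cR:\ \|\vp\|_{H^2}\le1\ \text{ or }\ \|\nabla\vp\|\le\delta\}.
\end{equation}
A field $\vp\in\mathcal T$ has a single mode in $\theta$, and $\partial_y(r\vp_y)=-in\vp_\theta$. Hence
\begin{equation}\label{T}
\|\nabla\vp\|_\delta\ls\delta^{1/2},\qquad \|\rho^{-1/2}\nabla\vp\|\ls\Lambda^{1/2},\qquad |\vp|\ls\delta\ \text{ and }\ |\vp_y|\ls\delta^2\ \text{ in }\Om_\delta .
\end{equation}
The leading force on the roll will be the Reynolds stress
\[
\cF_*(\vp)=\frac{\kappa^2}{\alpha}\int b_y\,u^1_\theta\,\partial_y\bar\vp_\theta .
\]

\begin{proposition}\label{roll}
For $V\in\cR$ and $\vp\in\mathcal T$,
\[
\nu^{-2}\cL^\sigma_B\big(\nu V+we_z+\alpha u(V),\vp\big)=(\cA^0+\sigma\cM^0)(V,\vp)-\lambda(V)\cF_*(\vp)+O\big(\Lambda^{-1/2}\|V\|_\cR\big).
\]
\end{proposition}

\begin{proof}
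Let $\|V\|_\cR\le1$. We use \eqref{T} throughout, together with the fact that $M\vp$ is orthogonal to $e_z$. The corrections to the mass terms obey the same bounds as those to the viscous terms, and we omit them.

\emph{The term in $V$.} We have $|(\cA-\cA^0)(V,\vp)|\ls\e\|\nabla V\|\|\nabla\vp\|_\delta\ls\delta^{1/2}$. The forms $\cB^0(B,V,\vp)$ and $\cB^0(V,B,\vp)$ vanish, since $\av B$ is parallel to $e_z$. In $\cB-\cB^0$, the part $Ue_z$ of $B$ enters only through $U\partial_zM$ and $\nabla(UM_{yz}e_y)$, which are $O(\e\delta)$. Therefore
\[
|\cB(B,V,\vp)|+|\cB(V,B,\vp)|\ls\e\delta\|V\|\|\vp\|_\delta+\e\|b+\beta\|_{L^6}\|V\|_{L^3}\|\nabla\vp\|_\delta\ls\nu\delta^{1/3}.
\]
So $\nu^{-1}\cL_B^\sigma(V,\vp)=(\cA^0+\sigma\cM^0)(V,\vp)+O(\delta^{1/3})$.

\emph{The term in $w$.} The part of $M(we_z)$ orthogonal to $e_z$ is $M_{yz}w\,e_y$. It is supported in $\Om_\delta$, and its gradient is $O(\e\delta)$ by \eqref{west}. Thus $|\nu\cA(we_z,\vp)|\ls\nu\e\delta^2=\kappa\nu^2$. Since $B_\theta=0$,
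\[
\cB(B,we_z,\vp)=\int B\cdot\nabla(M_{yz}w)\,M_{yy}\bar\vp_y,\qquad \cB(we_z,B,\vp)=-\int w\,(MB)_y\,\partial_zM_{yy}\,\bar\vp_y .
\]
Both are $O(\e\delta^3\int_{\Om_\delta}|B|)=O(\e\delta^5)=O(\kappa\nu^2)$. So $\nu^{-2}\cL_B^\sigma(we_z,\vp)=O(\kappa)=O(\Lambda^{-1/2})$.

\emph{The term in $u$.} We claim that, for every $u\in X_n$,
\begin{equation}\label{claim}
\cL_B^\sigma(u,\vp)=-\int b_y\,u_\theta\,\partial_y\bar\vp_\theta+O(\alpha\|u\|_X).
\end{equation}
Let $\|u\|_X\le1$. As $\cA^0(u,\vp)=0$, the viscous term is $O(\nu\e\|\nabla u\|\|\nabla\vp\|_\delta)=O(\alpha)$. Write both convective terms in the second form of \eqref{skew}, and replace $M$ by $I$. For the parts $Ue_z$, $b$ and $\beta$ of $B$, the errors are bounded respectively by constants times
\[
\e\delta\|u\|_\delta\big(\|\vp\|_\delta+\delta\|\nabla\vp\|_\delta\big),\qquad \e\|b\|_{L^\infty}\|u\|_\delta\|\nabla\vp\|_\delta,\qquad \e\|\beta\|_{L^6}\|u\|_{L^3(\Om_\delta)}\|\nabla\vp\|_\delta .
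\]
All three are $O(\alpha)$ by \eqref{in1} and \eqref{L6}. What remains is
\begin{equation}\label{flat}
-\int(b_y+\beta_y)\Big[u^\sharp\cdot\partial_y\bar\vp+\big((u^\sharp\cdot\nabla)\bar\vp\big)_y\Big].
\end{equation}
If $\|\vp\|_{H^2}\le1$, the contribution of $\beta_y$ is at most
\[
2\|\beta_y\|\|u^\sharp\|_{L^3}\|\nabla\vp\|_{L^6}\la\alpha\delta^{1/6}.
\]
If $\|\nabla\vp\|\le\delta$, we use Ladyzhenskaya's inequality in each cross-section and obtain the bound
\[
C\delta\big(\|\beta_y\|\|\nabla\beta\|\|u^\sharp\|\|\nabla u\|\big)^{1/2}\la\alpha\delta^{1/4}.
\]
Finally, the bracket in \eqref{flat} is
\[
u_\theta\,\partial_y\bar\vp_\theta+O\Big(|u_y||\nabla\vp|+y|u^\sharp|\big(|\nabla\vp|+|\vp|/y\big)\Big).
\]
Since $|b_y|\ls\alpha$, estimate \eqref{in1} completes the proof of \eqref{claim}.

We apply \eqref{claim} to $u(V)$ and multiply by $\alpha\nu^{-2}=\kappa^2/\alpha$. By Proposition \ref{wave}, the error is $O(\kappa^2\Lambda^{1/2})$. Replacing $u_\theta$ by $\lambda(V)u^1_\theta$ in the integral costs at most
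\[
C\kappa^2\big\|\rho^{1/2}\big(u(V)-\lambda(V)u^{\rm app}\big)^\sharp\big\|\,\|\rho^{-1/2}\nabla\vp\|\ls\kappa^2\Lambda^{1/2}.
\]
This is $O(\Lambda^{-1/2})$ by \eqref{kap}.
\end{proof}

In the limit, the stress $\cF_*$ acts as a slip velocity. Let $V^\sigma$ be the smooth solution, in the cross-section, of the auxiliary problem
\begin{equation}\label{aux}
\begin{gathered}
(\sigma-\Delta)V^\sigma+\nabla q=0,\qquad \dv V^\sigma=0,\\
V^\sigma=-in\,e^{in\theta}e_\theta\ \text{ on } y=0,\qquad V^\sigma=0\ \text{ on } y=1\ \text{ (film only)}.
\end{gathered}
\end{equation}
Using \eqref{streak}, we set
\[
G(\sigma)=\lambda(V^\sigma),\qquad \Gamma=\tfrac53F_\infty^2H\kappa^2\Lambda .
\]

\begin{proposition}\label{lim}
The roll $Z=\mathcal S\cF_*$ satisfies $\|Z-\Gamma V^\sigma\|+\delta\|\nabla Z\|\ls\Lambda^{-1}$. The function $G$ is real and continuous on $[0,\infty)$, and tends to $0$ at infinity. Moreover $G(0)>0$, with
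\begin{equation}\label{G0}
G(0)=\frac{n^2}{4(n+1)(n+2)}\ \text{ (pipe)},\qquad G(0)=n^2\int_0^1\Psi(y)\frac{\sinh n(1-y)}{\sinh n}\,dy\ \text{ (film)},
\end{equation}
where
\[
\Psi(y)=\frac{y\sinh n\,\sinh n(1-y)-n(1-y)\sinh ny}{\sinh^2n-n^2}.
\]
\end{proposition}

\begin{proof}
By construction,
\[
\frac{b_y}\alpha=F_\infty\sum_kc_ke^{ikz}+O\Big(y+\frac\delta\rho\Big),\qquad u^1_\theta=-\frac{in\,e^{in\theta}}{\rho}\sum_kq_ke^{ikz}+O\Big(1+\frac\delta{\rho^2}\Big).
\]
Since $c_{-k}=\bar c_k$, the harmonics all contribute with the same sign:
\[
\alpha^{-1}\av{b_yu^1_\theta}=-\frac53F_\infty^2H\,\frac{in\,e^{in\theta}}\rho+O\Big(1+\frac\delta{\rho^2}\Big).
\]
In particular $|\cF_*(\vp)|\ls\delta^{-1/2}\|\nabla\vp\|$, so $\delta\|\nabla Z\|\ls\delta^{1/2}$. If $\vp\in\cR\cap H^2$, then $\partial_y\vp_\theta$ is H\"older continuous near $y=0$. As $\int_0^1dy/\rho=\Lambda+O(1)$,
\[
\cF_*(\vp)=\Gamma\big(-in\,e^{in\theta}\partial_y\bar\vp_\theta\big)\big|_{y=0}+O(\kappa^2\|\vp\|_{H^2}).
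\]
By Green's formula, the boundary term is $\Gamma\int V^\sigma\cdot(\sigma-\Delta)\bar\vp$. On the other hand, $\cF_*(\vp)=\int Z\cdot(\sigma-\Delta)\bar\vp$. Duality gives $\|Z-\Gamma V^\sigma\|\ls\kappa^2$.

The same duality bounds $\|V^\sigma\|$ uniformly for $\sigma\ge0$. The solution of \eqref{streak} with $V=V^\sigma$ is then bounded in $H^2$, and is $O(\sigma^{-1/2})$ in $H^1$. Hence $G(\sigma)=O(\sigma^{-1/4})$. Continuity is clear. The function $G$ is real because $e^{-in\theta}V^\sigma_y$ solves a real boundary value problem, with derivative $-n^2$ at $y=0$.

For $\sigma=0$ the stream function is biharmonic. In the pipe this gives $V^0_y=-\frac{n^2}2(r^{n-1}-r^{n+1})e^{in\theta}$. Testing \eqref{streak} with $r^ne^{-in\theta}$, we find
\[
G(0)=\frac{n^2}2\int_0^1(r^{n}-r^{n+2})\,r^{n+1}dr=\frac{n^2}{4(n+1)(n+2)}.
\]
In the film, $V_y^0=-n^2\Psi e^{in\theta}$, and we test with $e^{-in\theta}\sinh n(1-y)/\sinh n$. Finally $\Psi>0$ on $(0,1)$, since $y\sinh n>\sinh ny$ and $\sinh n(1-y)>n(1-y)$.
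\end{proof}

The limit problem is therefore the Stokes system for $V$ and equation \eqref{streak} for $w$, coupled by the wall law $V_\theta=-\Gamma\,\partial_\theta\partial_yw$ on $y=0$. Its dispersion relation is $\Gamma G(\sigma)=1$. By \eqref{taustar} and \eqref{kap}, $\Gamma G(0)=(\tau/\tau_*)^{4/3}+o(1)$. We can now state the main result.

\begin{theorem}[Instability]\label{main}
Consider the film or the pipe, with any smooth non-constant periodic profile $h$ of mean zero. Let $\tau_*$ be given by \eqref{taustar} and \eqref{G0}, and let $\tau_*<\tau_1<\tau_2$. There is $a_0>0$ such that, whenever $0<a<a_0$ and
\[
R=\tau\,a^{-3/2}|\log a|^{-3/4},\qquad \tau_1\le\tau\le\tau_2,
\]
the linearization of \eqref{NS}--\eqref{BCs} at the laminar flow $u^a_R$ has a solution $e^{\sigma t/R}v$ with $\sigma>0$ and $v\ne0$ of order $n$. As $a\to0$, $\sigma$ stays in a compact subset of $(0,\infty)$, and
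\[
G(\sigma)=G(0)\,(\tau_*/\tau)^{4/3}+o(1).
\]
\end{theorem}

\begin{proof}
By Propositions \ref{wave} and \ref{roll} and by \eqref{dual}, problem \eqref{ev} is equivalent to $u=u(V)$ and
\begin{equation}\label{red}
V=\lambda(V)Z+KV,
\end{equation}
where $K$ is a linear operator on $\cR$ of norm $O(\Lambda^{-1/2})$. Both $K$ and $Z$ depend continuously on $(\sigma,R)$. Equation \eqref{red} has a nonzero solution if and only if
\[
\Xi(\sigma,R):=1-\lambda\big((I-K)^{-1}Z\big)=0 .
\]
By \eqref{west} and Proposition \ref{lim},
\begin{equation}\label{Xi}
\Xi(\sigma,R)=1-\Big(\frac\tau{\tau_*}\Big)^{4/3}\frac{G(\sigma)}{G(0)}+o(1),
\end{equation}
uniformly for $(\sigma,\tau)$ in compact subsets of $[0,\infty)\times(0,\infty)$.

The reflection $\theta\mapsto-\theta$ followed by complex conjugation acts on fields of order $n$. It preserves the equations, fixes $u^1$ and $Z$, commutes with $K$ and conjugates $\lambda$. So $\Xi$ is real. Choose $\sigma_1$ with $G(\sigma_1)<G(0)(\tau_*/\tau_2)^{4/3}$. For $a$ small, \eqref{Xi} gives $\Xi(0,R)<0<\Xi(\sigma_1,R)$. Hence $\Xi(\cdot,R)$ vanishes in $(0,\sigma_1)$. The last assertions follow from \eqref{Xi}.
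\end{proof}

\begin{theorem}[Loss of uniqueness]\label{bif}
Let $0<\tau_1<\tau_*<\tau_2$. For every small $a>0$ there is $R_a$ with
\[
\tau_1\le R_a\,a^{3/2}|\log a|^{3/4}\le\tau_2
\]
such that $(R_a,u^a_{R_a})$ is the limit in $\mathbb R\times H^1$ of a sequence $(R_i,u_i)$ of steady solutions of \eqref{NS}--\eqref{BCs} which depend on $\theta$.
\end{theorem}

\begin{proof}
Let $\mathcal H$ be the real space of divergence free periodic $H^1$ fields in $\Om^a$ which vanish on the walls and are invariant under the reflection $\theta\mapsto-\theta$. It is the orthogonal sum of the subspaces $\mathcal H_p$, $p\ge0$, with spanwise wavenumber $pn$. The fields of $\mathcal H_0$ are two-dimensional. After inversion of the Stokes operator, the steady problem for $u-u^a_R$ is a compact perturbation of the identity on $\mathcal H$. Its linearization preserves each $\mathcal H_p$.

Fix $a$. The linearization is invertible on $\mathcal H_0$ by Theorem \ref{lam}. For large $p$ it is coercive on $\mathcal H_p$ for all $R\le a^{-3/2}$, since $\|\nabla v\|\gtrsim p\|v\|$ there. On each remaining $\mathcal H_p$, it is analytic in $R$ and equals the identity at $R=0$. So it is singular for finitely many $R$ only. We can thus choose $R_-<R_+$ at which it is invertible on $\mathcal H$, corresponding to values of $\tau$ in $[\tau_1,\tau_2]$ close to the two ends. Let $i_p(R_\pm)\in\{-1,1\}$ be its Leray--Schauder index on $\mathcal H_p$.

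We show that $i_1(R_-)\ne i_1(R_+)$. Identify $\mathcal H_1$, through $T$, with the fields of order $n$ fixed by the symmetry used in the previous proof. Add to $\cL_B$ the rank-one form $\nu^2\lambda(V)\cF_*(\vp)$, with $\cF_*$ extended by zero on $X_n$. This replaces \eqref{red} by $V=KV$. The modified form is therefore invertible on $[R_-,R_+]$, and its index is constant there. The determinant of $\cL_B$ relative to it is $\Xi(0,R)$, which changes sign between $R_-$ and $R_+$ by \eqref{Xi}.

Let $p\ge1$ be the largest integer with $i_p(R_-)\ne i_p(R_+)$. The subspace $\bigoplus_{q\ge0}\mathcal H_{qp}$ is invariant under the nonlinear problem. On it, the indices of the trivial solution at $R_-$ and $R_+$ are opposite. By homotopy invariance of the degree, as in Krasnosel'skii's theorem \cite[\S II.3]{Kie}, nontrivial solutions accumulate at some $(R_a,0)$ with $R_-<R_a<R_+$. Near this point they do not belong to $\mathcal H_0$, where the linearization is invertible.
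\end{proof}

\section{Concluding remarks}\label{s7}

An eigenvalue with positive real part implies nonlinear instability in the sense of Lyapunov, by the linearization principle \cite{Yud}. Theorems \ref{lam} and \ref{main} thus give unstable steady flows which converge in $H^1$ to the Couette or the Hagen--Poiseuille flow, in domains whose walls converge in $C^\infty$. They are driven only by the sliding wall or by the pressure gradient. For the pipe with $h=\cos kz$, the constant \eqref{taustar} is smallest for $n=3$ and $k^2=18$, where $\tau_*\approx40.5$. The usual Reynolds number of the pipe, based on the diameter and the mean velocity of $Ue_z$, is $R/2$.

Both theorems are invariant under a dilation of the cell. They apply to a film of any thickness $\epsilon$, with roughness of period $\epsilon L$ and height of order $\epsilon a$, if $R$ is the Reynolds number based on the gap. For a fixed viscosity the growth rate is proportional to $\epsilon^{-2}$. Making the film thinner at fixed $R$ therefore does not restore the two-dimensional flow on which the Reynolds equation of \cite{BP} is based.

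Three questions are left open. First, we obtain an upper bound for the critical Reynolds number, and the exact asymptotic threshold of the steady mode of order $n$. We do not exclude that another mode becomes unstable earlier. Second, our estimates require $\tau$ to stay bounded, so they do not describe a fixed rough domain as $R\to\infty$. Third, we have considered a Newtonian fluid adhering to the rough wall. The micropolar coupling and the free boundary condition of \cite{BP} modify the wall layer and are not covered.

\end{document}
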